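\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\vep}{\varepsilon}
\newcommand{\vth}{\vartheta}
\newcommand{\vs}{\varsigma}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\ot}{\otimes}

\title{Non-Gaussian scaling for the near-critical spread-out\\ contact process in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the contact process on $\Z^d$, $d=2,3$, with infection range $L$, on the time scale $T\asymp L^{2d/(4-d)}$ at which the local mean-field regime of van der Hofstad and Sakai ends. We prove that, in a window of width $1/T$ around the critical infection rate, the rescaled process converges as $L\to\infty$ to a continuous measure-valued Markov process. The limit is self-dual, Euclidean invariant and independent of the infection kernel, and it is not super-Brownian motion. This constructs the continuum theory of directed percolation, known as Reggeon field theory, in $2+1$ and $3+1$ dimensions.

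The proof is based on an inclusion-exclusion expansion and an induction showing that any two approximations agree to all orders at short times. Self-duality then turns this agreement into uniqueness of the limit at all times.
\end{abstract}

\section{Introduction and results}
\subsection{Introduction}

In the spread-out contact process on $\Z^d$, infected sites recover at rate 1 and transmit the infection, at total rate $\lambda$, to sites within distance $L$. Van der Hofstad and Sakai \cite{HS04} showed that the critical two-point function is Gaussian when $d>4$ and $L$ is large. For $d\le4$ they obtained Gaussian behaviour on a time scale $T$, provided that $L\asymp T^b$ with $b>(4-d)/2d$. Higher-point functions were treated in \cite{HS10}. Earlier, Durrett and Perkins \cite{DP99} had proved convergence to super-Brownian motion for $L^d\asymp T$ when $d\ge3$, and for $L^2\asymp T\log T$ when $d=2$.

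In all these limits the interaction between infected sites survives only in constants. Below four dimensions it should become macroscopic at $b=(4-d)/2d$. The expected limit is Reggeon field theory \cite{CS80,Ja81}, on which the physical description of the directed percolation universality class rests. Formally, it is the equation
\begin{equation}\label{spde}
\partial_tu=\tfrac12\Delta u+\theta u-u^2+\sqrt{2u}\,\dot W,
\end{equation}
where $\dot W$ is space-time white noise. Mueller and Tribe \cite{MT95} proved this convergence for $d=1$. For $d=2,3$ the solution without the term $u^2$ is a singular measure, so that $u^2$ has no meaning, and $\theta$ needs an infinite renormalization. Competition between two different super-Brownian populations has been constructed in these dimensions \cite{EP94,My99}. To our knowledge, the self-interacting process \eqref{spde} has not. The analogous problem for the Ising model, convergence of Kac--Ising dynamics to $\Phi^4_d$, was solved in \cite{MW17,GMW25} by expanding around a Gaussian field. This is not available for the degenerate noise in \eqref{spde}.

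In this paper we prove that the contact process has a non-trivial scaling limit at $b=(4-d)/2d$, for $d=2$ and $d=3$.

\subsection{The spread-out contact process and main results}

Let $D=D_L$ be a probability distribution on $([-L,L]^d\cap\Z^d)\setminus\{o\}$, invariant under the lattice symmetries, with variance $\sigma^2=\sum_x|x|^2D(x)$. We assume that, for constants independent of $L$,
\begin{equation}\label{assD}
\sup_xD(x)\le CL^{-d},\qquad 1-\hat D(k)\ge c\min(1,L^2|k|^2)\quad(k\in[-\pi,\pi]^d).
\end{equation}
Then $\sigma\asymp L$. The uniform distribution is an example. The set $\mathbf C_t$ of infected sites loses each of its sites at rate 1, and gains $x$ at rate $\lambda\sum_{y\in\mathbf C_t}D(x-y)$. Let $\lambda_{\rm c}(L)$ be the threshold for survival. Put
\begin{equation}\label{scales}
T=(\sigma^2/d)^{d/(4-d)},\qquad \vep=T^{-2/d},\qquad X^L_t=\frac1T\sum_{x\in\mathbf C_{Tt}}\delta_{\vep x}.
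\end{equation}
For $f\ge0$ on $\R^d$, let $\bar f(x)$ be its average over the cube of side $\vep$ centred at $x\in\vep\Z^d$. Let $\Pi(f)$ contain each $x\in\vep\Z^d$ independently with probability $1-e^{-\bar f(x)/T}$. If $\vep\mathbf C_0=\Pi(f)$, then $X_0^L$ approximates $f(x)dx$. We write $\mathcal M$ for the Radon measures on $\R^d$ with the vague topology, and $C_c^+$ for the non-negative continuous functions of compact support.

\begin{thm}\label{thm1}
Let $d\in\{2,3\}$. There is a sequence $\lambda_L\to1$ with the following property. Suppose that $T(\lambda-\lambda_L)\to\theta\in\R$ and $\vep\mathbf C_0=\Pi(f)$, where $f\in C_c^+$. Then $X^L$ converges in distribution in the Skorokhod space $D([0,\infty),\mathcal M)$ to a continuous Markov process $X$. Its law $\mathbf P_f^\theta$ has the following properties.
\begin{enumerate}
\item[(a)] It is self-dual: $\mathbf E^\theta_f\,e^{-X_t(g)}=\mathbf E^\theta_g\,e^{-X_t(f)}$ for all $f,g\in C_c^+$.
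\item[(b)] It is covariant under all isometries of $\R^d$.
\item[(c)] The family $(\mathbf P^\theta_f)$ does not depend on the kernels $D_L$, up to a shift of $\theta$.
\end{enumerate}
\end{thm}

The next theorem concerns the two-point function, and shows that the limit is interacting. We write $p_t$ for the density of standard Brownian motion at time $t$.

\begin{thm}\label{thm2}
For $\lambda$ as in Theorem~\ref{thm1}, $\mathbf C_0=\{o\}$ and $t>0$, the function $x\mapsto T^2\,\P(\lfloor x/\vep\rfloor\in\mathbf C_{Tt})$ converges in $L^1(\R^d)$ to a function $G_t$, and
\[
\int f\,(G_t*g)=\lim_{s\downarrow0}s^{-1}\mathbf E^\theta_{sf}X_t(g)\qquad(f,g\in C_c^+).
\]
As $t\downarrow0$, we have $\|G_t-p_t\|_{L^1}\to0$ and
\begin{equation}\label{nontriv}
\Big(\int G_t\Big)^2-\int G_{2t}\asymp t^{(4-d)/2}.
\end{equation}
\end{thm}

The first moments of a superprocess form a semigroup, so \eqref{nontriv} shows that $X$ is not a super-Brownian motion. Finally, the window in Theorem~\ref{thm1} is the critical window.

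\begin{thm}\label{thm3}
For $d\in\{2,3\}$, $\lambda_{\rm c}(L)=\lambda_L+O(1/T)$.
\end{thm}

In particular, the exactly critical processes are tight, and each limit point is one of the laws $\mathbf P_f^\theta$. Thus the condition $b>(4-d)/2d$ of \cite{HS04} is sharp. For the uniform kernel, $T(\lambda_{\rm c}-1)$ has order $\log L$ when $d=2$ and $L^3$ when $d=3$ \cite{BDS89}. This is the infinite renormalization of $\theta$ in \eqref{spde}.

We define $\lambda_L$ implicitly, by normalizing the mean population at a fixed rescaled time. We do not prove that $T(\lambda_{\rm c}-\lambda_L)$ converges. Nor do we formulate a martingale problem for \eqref{spde}: the process is constructed as the scaling limit.

Several ideas come from earlier work. Our diagrams are tree-graph bounds in the sense of \cite{AN84}. Bounding errors by the full two-point function, so that counterterms never appear, is the principle behind \cite{BFS83,Bo93} and the lace expansion. Uniqueness through approximate self-duality was used in \cite{My99}. Our summation over dyadic scales resembles the sewing lemma \cite{Gu04}, and replacing one short time interval at a time by matching moments resembles the argument of \cite{Ts24} for the stochastic heat flow.

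\section{Outline of the proof}

We state here the main propositions and deduce Theorems~\ref{thm1}--\ref{thm2} from them. The propositions are proved in Sections~\ref{s:two}--\ref{s:cont}, and Theorem~\ref{thm3} in Section~\ref{s:crit}. Throughout,
\[
\gamma=1-d/4\in\{\tfrac12,\tfrac14\}.
\]

\subsection{Rescaling}

From now on the lattice is $\vep\Z^d$, or an isometric copy of it, and $D$ is transported to this lattice. By \eqref{assD}--\eqref{scales}, each cell has volume $T^{-2}$, the range of $D$ is at most $CT^{-1/2}$, and
\begin{equation}\label{Dres}
T\sum_x|x|^2D(x)=d,\qquad\|D\|_2\le CT^{-\gamma},\qquad T(1-\hat D(k))\ge c\min(T,|k|^2)
\end{equation}
for $k\in[-\pi/\vep,\pi/\vep]^d$. Here $\|\cdot\|_p$ refers to counting measure, while $\|\cdot\|_{L^p}$ and $\la\cdot,\cdot\ra$ refer to Lebesgue measure. Lattice functions are extended to be constant on cells. The \emph{density} of a set $A$ is the function $T\one_A$.

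We use the graphical representation \cite{Li99}, with arrows from $x$ to $y$ at rate $TD(y-x)$ and recovery marks at rate $\delta T$, where $\delta=1/\lambda$. Let $\xi^A_t$ be the set reached at time $t$ from $A\times\{0\}$, and let $X_t$ denote the density of the infected set. Time now runs at speed $T/\lambda$ rather than $T$. This makes no difference, because $\lambda\to1$ and we prove asymptotic equicontinuity in time. We use the Harris--FKG inequality, the BK inequality for disjoint paths \cite{BG91,vdB96}, Russo's formula and the Mecke formula for Poisson processes. Since $e^{-\la X_t,g\ra}$ is the conditional probability of avoiding an independent copy of $\Pi(g)$, time reversal gives
\begin{equation}\label{dual}
\E_{\Pi(f)}e^{-\la X_t,g\ra}=\E_{\Pi(g)}e^{-\la X_t,f\ra}.
\end{equation}

\subsection{Bounds on the two-point function}

Let $\tau_t(x)=\P(x\in\xi^o_t)$, $\nu_t=\|\tau_t\|_1$ and $H_t(z)=\sum_w\P(w,w+z\in\xi_t^o)$. For $b\ne b'$, the tree-graph inequality bounds $\P(b,b'\in\xi^o_t)$ by
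\begin{equation}\label{tree}
V_t(b,b')=T\int_0^t\sum_{v,v'}\tau_{t-u}(v)D(v'-v)\big[\tau_u(b-v)\tau_u(b'-v')+\tau_u(b'-v)\tau_u(b-v')\big]du.
\end{equation}
Hence, for $z\ne o$,
\[
H_t(z)\le\bar H_t(z):=2T\int_0^t\nu_{t-u}\,(\tau_u*D*\tau_u)(z)\,du.
\]
Let $W(x)$ count the sites $w$ with $(o,0)\to(w,s)\to(x,s+t)$. Then $(\tau_s*\tau_t-\tau_{s+t})(x)=\E(W(x)-1)_+\ge0$. By time reversal,
\begin{equation}\label{CK}
\|\tau_s*\tau_t-\tau_{s+t}\|_1\le\sum_x\E\binom{W(x)}2=\frac12\sum_{z\ne o}H_s(z)H_t(z)\le\|\bar H_s\|_2\|\bar H_t\|_2.
\end{equation}

\begin{prop}[Two-point function]\label{p:two}
There is a sequence $\delta^0_L\to1$ such that the following bounds hold for $\delta=\delta_L^0-\vth/T$ and large $L$, uniformly for $\vth$ and $t$ in bounded sets:
\begin{gather}
|\nu_t-1|\le Ct^\gamma,\qquad\sum_x|x|^q\tau_t(x)\le C_q(t\vee T^{-1})^{q/2}\quad(q\ge1),\label{b1}\\
T\|D*\tau_t\|_2\le Ct^{-d/4},\qquad\|\bar H_t\|_2\le Ct^\gamma,\label{b2}\\
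T\|\tau_t\|_2\le Ct^{-d/4}\quad(t\ge T^{-1/2}),\label{b3}\\
\limsup_{L\to\infty}\|T^2\tau_t-p_t\|_{L^1}\le Ct^{\gamma/2}.\label{b4}
\end{gather}
Moreover, for every $A>0$, whenever $t\le1$, $|\vth|t\le A$ and $\delta>0$,
\begin{equation}\label{shift}
\|\partial_\vth\tau_t-t\tau_t\|_1\le C_At^{1+2\gamma},\qquad\|\tau_t^\vth-e^{\vth t}\tau^0_t\|_1\le C_At^{2\gamma}.
\end{equation}
\end{prop}

A sequence of models, indexed by $j$, is \emph{admissible} if $L\to\infty$ and $\vth$ stays bounded. We suppress $j$, and $o(1)$ refers to $j\to\infty$. By \eqref{CK} and \eqref{b4}, $T^2\tau_t$ is within $Cs^{\gamma/2}+o(1)$ of $\sum_x\tau_{t-s}(x)p_s(\cdot-x)$ in $L^1$. With \eqref{b1}, this shows that $T^2\tau_t$ is precompact in $L^1$ for each $t>0$. Another application of \eqref{CK} and \eqref{b1} then gives asymptotic equicontinuity in $t>0$.

\subsection{Expansion}

For finite sets $I,J$, define
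\[
\chi_t(I,J)=\sum_{I'\subset I}(-1)^{|I\setminus I'|}\one\{J\subset\xi_t^{I'}\}.
\]
Say that $(I,J)$ is \emph{covered} if every point of $I\times\{0\}$ is connected to $J\times\{t\}$, and $J\subset\xi_t^I$. For tuples $a,b$ of $m,n\ge1$ distinct sites, with underlying sets $I,J$, put
\[
M_t^{m,n}(a,b)=\frac1{m!}\E\chi_t(I,J),\qquad Q_t^{m,n}(a,b)=\P((I,J)\text{ is covered}).
\]
Both are zero if $a$ or $b$ has a repeated entry. We also set $M^{m,0}=M^{0,n}=0$.

\begin{prop}[Expansion]\label{p:exp}
We have $|M_t^{m,n}|\le CQ_t^{m,n}$. For finite $A$, distinct $b_1,\dots,b_n$ and $N>n$,
\begin{equation}\label{exp1}
\Big|\P(b_1,\dots,b_n\in\xi_t^A)-\sum_{m<N}\sum_{a\in A^m}M_t^{m,n}(a,b)\Big|\le C\sum_{a\in A^N}Q_t^{N,n}(a,b).
\end{equation}
For $N\ge m+n$, pointwise and with matrix products,
\begin{equation}\label{exp2}
\Big|M_{s+t}^{m,n}-\sum_{k<N}M_s^{m,k}M_t^{k,n}\Big|\le CQ_s^{m,N}Q_t^{N,n}.
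\end{equation}
The constants depend only on $m,n,N$.
\end{prop}

\subsection{Bounds on the expansion}

For a kernel $K$ on $(\R^d)^m\times(\R^d)^n$, let $\|K\|$ be the $L^2$ operator norm of its \emph{absolute value}. We identify a lattice kernel $K$ with the step kernel $T^{m+n}K$. This preserves operator norms, products and tensor products, and it lets us compare different lattices. Let $P_t$ be convolution with $p_t$, and let $\Gamma_t$ be the symmetrized tensor power of $P_t$ of the appropriate order.

We write $K_t=\cO(t^\alpha)$ if $\limsup_j\|K_t\|\le Ct^\alpha$ for all $t\in\{1,\frac12,\frac14,\dots\}$, and $K_t=\cO(t^\infty)$ if this holds for every $\alpha$. The same notation is used for numbers. Given a second admissible sequence, whose quantities carry primes, put
\[
\Delta_t^{m,n}=M_t^{m,n}-M_t'^{\,m,n}.
\]

\begin{prop}[Bounds on the coefficients]\label{p:bd}
For admissible sequences the following hold.
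\begin{enumerate}
\item[(i)] $\|Q_t^{m,n}\|\le Ct^{\gamma|m-n|}$, uniformly in $j$ and in bounded $t$.
\item[(ii)] $M_t^{m,n}=\one\{m=n\}\Gamma_t+\cO(t^{\gamma/2})$.
\item[(iii)] Split the $m+n$ variables into two non-empty groups, of types $(m_1,n_1)$ and $(m_2,n_2)$, and let $\kappa>0$. The restriction of
$m!M_t^{m,n}-m_1!M_t^{m_1,n_1}\ot m_2!M_t^{m_2,n_2}$
to the set where the groups are at distance at least $t^{1/2-\kappa}$ is $\cO(t^\infty)$.
\item[(iv)] $\Delta_t^{1,2}$ and $\Delta_t^{2,1}$ are $\cO(t^{\gamma+\gamma/16})$.
\end{enumerate}
\end{prop}

\subsection{Induction}

Two admissible sequences are \emph{matched} if $t^{-1}\limsup_j|\nu_t-\nu_t'|\to0$ as $t=2^{-i}\to0$.

\begin{prop}[Agreement to all orders]\label{p:ind}
Consider two admissible sequences.
\begin{enumerate}
\item[(i)] If $a_t=\lim_j(\nu_t-\nu'_t)$ exists for all $t=2^{-i}$, then $a_t/t$ has a finite limit as $i\to\infty$.
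\item[(ii)] If the sequences are matched, then $\Delta_t^{m,n}=\cO(t^\infty)$ for all $m,n$.
\end{enumerate}
\end{prop}

Thus a single real parameter governs the short-time behaviour. No convergence of the expansion as $N\to\infty$ is claimed or needed.

\subsection{Continuum limit}

Fix dyadic rationals $0<t_1<\dots<t_r$ and $g_1,\dots,g_r\in C_c^+$. In an independent copy of the primed model, let $Y_0$ be the density of the set of sites $x$ such that $(x,0)$ is connected to $\bigcup_l\Pi'(g_l)\times\{t_l\}$, the sets $\Pi'(g_l)$ being independent. Let $T_*=T\wedge T'$, and let $\vs=\vs_j\to0$ with $\vs\ge T_*^{-1/4}$. Write $(\cF_s)$ for the filtration of the unprimed process.

\begin{prop}[Continuum limit]\label{p:cont}
Start two matched sequences from $\Pi(f)$ and $\Pi'(f)$, where $f\in C_c^+$. Each is tight, with continuous limit points. For every $s\ge0$,
\begin{equation}\label{hybrid}
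\E\Big|\E\big[e^{-\sum_l\la X_{s+t_l},g_l\ra}-e^{-\la X_s,P_\vs Y_0\ra}\,\big|\,\cF_s\big]\Big|\to0.
\end{equation}
Moreover,
\begin{equation}\label{same}
\E e^{-\sum_l\la X_{t_l},g_l\ra}-\E e^{-\sum_l\la X'_{t_l},g_l\ra}\to0,\qquad\|T^2\tau_{t_1}-T'^2\tau'_{t_1}\|_{L^1}\to0.
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm1} assuming Propositions~\ref{p:two}--\ref{p:cont}]
By \eqref{b1} and \eqref{shift}, we can fix $t_\star=2^{-i}$ so small that $|\nu_{t_\star}-e^{\vth t_\star}|\le\frac1{100}$ and $\partial_\vth\nu_{t_\star}\ge t_\star/10$ for $|\vth|t_\star\le2$. Define $\lambda_L$ by $\nu_{t_\star}=1$. The corresponding $\vth$ satisfies $|\vth|t_\star\le1$. Adding $(\theta+o(1))/T$ to $\lambda$ adds $\theta+o(1)$ to $\vth$. By \eqref{shift}, it therefore adds $\theta t+O(t^{1+\gamma})+o(1)$ to $\nu_t$.

Take two sequences of ranges, with $\lambda=\lambda_L$, and pass to a subsequence along which all $a_t$ exist. Let $\mathfrak m=\lim a_t/t$. After adding $\mathfrak m$ to $\vth'$, the sequences are matched. By \eqref{same}, we then still have $\nu'_{t_\star}\to1$, which forces $\mathfrak m=0$. So the original sequences are matched, and they remain so when both are shifted by $\theta+o(1)$. By Proposition~\ref{p:cont}, all limit points have the same finite-dimensional distributions. This proves convergence.

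Part (a) follows from \eqref{dual}. Part (b) holds because a sequence is matched with its image under an isometry. For (c), Proposition~\ref{p:ind}(i) gives a shift that matches the two families along a subsequence, for all $\theta$ simultaneously.

For the Markov property, apply \eqref{hybrid} to two copies of one sequence, with $r=1$, $t_1=t$ and $g_1=g$. At fixed times the convergence also holds in the weak topology, by \eqref{b1}. Since $\vs_j$ may tend to zero arbitrarily slowly, the conditional expectation of $e^{-X_{s+t}(g)}$ given $(X_u)_{u\le s}$ under $\mathbf P_f^\theta$ is the weak $L^2$ limit, as $\vs\downarrow0$, of
\[
\mathbf E_g^\theta\big[e^{-\mu(P_\vs X_t)}\big]\big|_{\mu=X_s}.
\]
It is therefore a function of $X_s$. This extends to non-dyadic $t$ by continuity of the paths.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2} assuming Propositions~\ref{p:two}--\ref{p:cont}]
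Convergence follows from \eqref{same}, precompactness and equicontinuity. The formula for $G_t$ follows from \eqref{linear} below, and $\|G_t-p_t\|_{L^1}\to0$ from \eqref{b4}. By \eqref{exp2} with $N=3$ and Proposition~\ref{p:bd}(i),
\[
\nu_t^2-\nu_{2t}=\frac12\sum_{z\ne o}H_t(z)^2+O(t^{4\gamma}).
\]
The sum is at most $Ct^{2\gamma}$. For small $t$ and large $L$, \eqref{var} below gives $\sum_{z\ne o}H_t(z)\ge Tt$, while \eqref{b1} gives $\sum_z|z|^2\bar H_t(z)\le CTt^2$. Hence mass at least $Tt/2$ lies on at most $CT^2t^{d/2}$ sites. By Cauchy--Schwarz the sum is at least $ct^{2\gamma}$. This proves \eqref{nontriv}.
\end{proof}

\section{Bounds on the two-point function}\label{s:two}

In this section we prove Proposition~\ref{p:two}. Let $q_t$ be the transition function of the walk with jump rates $TD$. By \eqref{Dres} and Fourier inversion,
\begin{equation}\label{walk}
\hat q_t(k)\le e^{-ct\min(T,|k|^2)},\qquad T\|D*q_t\|_2\le Ct^{-d/4},
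\end{equation}
and $T^2q_t\to p_t$ in $L^2$ and $L^1$ for fixed $t>0$. Fix $R\ge2$ with $e^{-cR/2}\le1/8$.

Let $t_0>0$ be a small constant, chosen below. By continuity in $\delta$, for large $L$ there is a $\delta^0_L\in(0,1)$ at which $\max_{t\le t_0}\nu_t=3/2$. We work at this value until Section~\ref{ss:cons}. Let $t^*$ be the first time at which $\nu_t=3/2$. For $0<t\le t^*$, write $t^*=kt+r$ with $0\le r<t$. Then $3/2\le\nu_t^k\nu_r$ and $\nu_r<3/2$. Hence $1\le\nu_t\le3/2$ on $[0,t^*]$. Put $\mu_t=\tau_t/\nu_t$.

\subsection{Induction hypotheses and their advancement}

The hypotheses at time $t\le t^*$, with a large constant $B$, are
\begin{equation}\label{IH}
T\|D*\tau_s\|_2\le Bs^{-d/4}\quad(s\le t),\qquad\sum_x|x|^2\mu_s(x)\le2ds\quad(1/T\le s\le t).
\end{equation}
They imply $\|\bar H_s\|_2\le CBs^\gamma$ for $s\le t$.

\paragraph{Initialization.}
We have
\[
\partial_s\tau_s(x)=T(D*\tau_s-\delta\tau_s)(x)-T\sum_yD(x-y)\P(x,y\in\xi_s^o).
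\]
Thus $\tau_s\le e^{(1-\delta)Ts}q_s$. For $s\le R/T$ this gives the first hypothesis. By Duhamel's formula, the two sides differ in $\ell^1$ by at most $e^RT\int_0^s\|D\|_2\|\bar H_u\|_2\,du\le CT^{-2\gamma}$. Using Cauchy--Schwarz with fourth moments, we obtain
\begin{equation}\label{base}
\|\mu_s-q_s\|_1\le Cs^{2\gamma},\qquad\sum_x|x|^2|\mu_s-q_s|(x)\le Cs^{1+\gamma}\qquad(1/T\le s\le R/T).
\end{equation}
So \eqref{IH} holds up to time $t^*\wedge R/T$.

\paragraph{Advancement.}
Assume \eqref{IH} at $t$. We prove it at $2t\wedge t^*$. Let $m_q(s)=\sum_x|x|^q\tau_s(x)$. Symmetry and $\tau_{2s}\le\tau_s*\tau_s$ give $m_4(2s)\le3m_4(s)+6m_2(s)^2$. Hence $m_4(s)\le Cs^2$ for $1/T\le s\le2t$. For $1/T\le s\le t\wedge t^*/2$, \eqref{CK} and Cauchy--Schwarz now give
\[
\|\mu_{2s}-\mu_s*\mu_s\|_1\le C_Bs^{2\gamma},\qquad\sum_x|x|^2|\mu_{2s}-\mu_s*\mu_s|(x)\le C_Bs^{1+\gamma}.
\]
Put $e_s=|\hat\mu_s(k)-\hat q_s(k)|$. By symmetry, $e_{2s}\le2e_s+C_Bs^{1+\gamma}|k|^2$. Summing over dyadic scales, starting from \eqref{base}, yields
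\[
e_s\le C_Bs^{1+\gamma}|k|^2\qquad(1/T\le s\le2t\wedge t^*).
\]
Letting $k\to0$ advances the second hypothesis, if $t_0$ is small.

In the same range of $s$ we claim that
\begin{equation}\label{four}
\sup_k|\hat\mu_s(k)-\hat q_s(k)|\le C_Bs^\gamma.
\end{equation}
If $s\min(T,|k|^2)\le R$, this follows from the previous display or from \eqref{base}. Otherwise $\hat q_{s/2}(k)\le1/8$, so $e_s\le e_{s/2}(\frac14+e_{s/2})+C_Bs^{2\gamma}$. For small $t_0$, \eqref{four} follows by induction over dyadic scales. By Parseval's identity and \eqref{walk},
\[
T\|D*\tau_{2s}\|_2\le\tfrac32T\|\mu_s*D*\tau_s\|_2\le(C+C_Bs^\gamma B)s^{-d/4}.
\]
This advances the first hypothesis, if we choose $B$ large and then $t_0$ small.

Thus \eqref{IH} holds at $t^*$. Also $t^*>t_0/2$. Otherwise \eqref{CK} would give $\nu_{2t^*}\ge9/4-C_Bt_0^{2\gamma}>3/2$, contradicting the choice of $\delta_L^0$.

\subsection{Consequences of the induction hypotheses}\label{ss:cons}

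First let $\vth=0$ and $t\le t_0/2$. We have proved \eqref{b2}. Iterating $0\le\log\nu_t\le\frac12\log\nu_{2t}+Ct^{2\gamma}$ up to scale $t_0$ gives $|\nu_t-1|\le Ct^\gamma$. Since $\nu_{1/T}=e^{1-\delta}+o(1)$, it follows that $\delta_L^0\to1$. The higher moments in \eqref{b1} follow by induction on $q\ge5$ from
\[
m_q(2s)\le3m_q(s)+C_q\sum_{0<i<q}m_i(s)m_{q-i}(s).
\]
Decomposing a path at its first arrow gives $\tau_t\le e^{-\delta Tt}\one_{\{o\}}+\int_0^tTe^{-\delta Ts}D*\tau_{t-s}\,ds$, and hence \eqref{b3}.

For \eqref{b4}, let $w=\mu_t*\mu_t-q_{2t}=(\mu_t-q_t)*(\mu_t+q_t)$. By \eqref{four} and \eqref{b3}, $T\|w\|_2\le Ct^{\gamma-d/4}$ for large $L$. Splitting the sum at $|x|=r\sqrt t$ gives $\|w\|_1\le C(t^\gamma r^{d/2}+r^{-2})$. Now take $r=t^{-\gamma/4}$ and use \eqref{CK}.

The bounds extend to bounded $t$ by $\tau_{s+t}\le\tau_s*\tau_t$. A given path of duration $t$ avoids extra recovery marks of rate $u$ with probability $e^{-ut}$. Therefore
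\begin{equation}\label{sandwich}
e^{-|\vth|t}\tau^0_t\le\tau_t^\vth\le e^{|\vth|t}\tau^0_t,
\end{equation}
which extends the bounds to bounded $\vth$.

Finally, let $W_s(x)$ count the sites at time $s$ on paths from $(o,0)$ to $(x,t)$. Russo's formula gives
\[
\partial_\vth\tau_t(x)=\int_0^t\P(W_s(x)=1)\,ds=t\tau_t(x)-\int_0^t\P(W_s(x)\ge2)\,ds.
\]
The first bound in \eqref{shift} follows from \eqref{CK} and \eqref{sandwich}. The second follows by integrating in $\vth$. \qed

\section{The expansion and its bounds}

\subsection{Proof of Proposition~\ref{p:exp}}

The sum defining $\chi_t(I,J)$ vanishes unless $(I,J)$ is covered, so $|M|\le CQ$. M\"obius inversion gives
\begin{equation}\label{mob}
\one\{J\subset\xi^A_t\}=\sum_{I\subset A}\chi_t(I,J).
\end{equation}
Let $S$ be the set of points of $A$ connected to $J\times\{t\}$. Only subsets of $S$ contribute, so truncation to $|I|<N$ is exact if $|S|<N$. If $|S|\ge N$, every $I\subset A$ with $|I|<N$ and $(I,J)$ covered extends to an $N$-subset of $S$ with the same property. At least one such $I$ exists if $J\subset\xi_t^A$. So the error is at most a constant times the number of these $N$-subsets. This proves \eqref{exp1}.

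Applying \eqref{mob} in two consecutive time intervals gives
\[
\chi_{s+t}(I,J)=\sum_Z\chi_s(I,Z)\tilde\chi_t(Z,J),
\]
where $\tilde\chi_t$ refers to $[s,s+t]$ and is independent of $\chi_s$. Repeat the preceding argument, with $S$ the set of sites at time $s$ on paths from $I$ to $J$, and with the property that both $(I,Z)$ and $(Z,J)$ are covered. If $(I,J)$ is covered, some $Z$ of size at most $m+n$ has this property. This proves \eqref{exp2}. \qed

\subsection{Diagrammatic bounds}

A \emph{witness} for $(I,J)$ is a union of open paths from $I\times\{0\}$ to $J\times\{t\}$ containing all these endpoints. One of its paths may be distinguished, and is then called the \emph{spine}. A \emph{branching point} has two outgoing directions and is the tail of an arrow. A \emph{merging point} has two incoming directions and is the head of an arrow. An arrow with such an endpoint is a \emph{node}. Removing the nodes leaves disjoint open paths, called \emph{lines}.

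A witness is \emph{reduced} if it has no stretch off the spine leading from a branching point to a merging point with no such points in between. Deleting such a stretch leaves a witness. So a covered pair has a reduced witness, with any prescribed open path from $I$ to $J$ as spine. In a reduced witness, a branch leaving a branching point off the spine is the root of a tree of branchings ending in $J$. The analogous statement holds backwards for merging points. Hence there are boundedly many combinatorial types for given $m,n$.

\begin{lem}\label{l:diag}
As a kernel in $(a,b)$, the probability that there is a reduced witness with $v$ nodes has norm at most $Ct^{\gamma v}$. If the spine must also join two points at distance at least $\frac12t^{1/2-\kappa}$, this kernel is $\cO(t^\infty)$.
\end{lem}

\begin{proof}
Fix the combinatorial type. By the Mecke formula and the BK inequality, the probability is bounded by a diagram with a factor $\tau$ for each line and a factor $TD$ for each node. The positions of the nodes are summed and their times are integrated.

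Assign to each branching point an outgoing line off the spine, and to each merging point an incoming line off the spine. No line is assigned twice, because the witness is reduced. For fixed times, the diagram is a composition of the operators given by the unassigned lines and by the nodes with their assigned lines, each tensored with an identity. An unassigned line has norm at most $C$.

For a non-negative translation-invariant lattice kernel with one argument on one side and two on the other, $KK^*$ is a convolution. Computing its total mass gives
\begin{equation}\label{flat}
\|K\|^2=\sum_z\Big(\sum_wK(o;w,w+z)\Big)^2.
\end{equation}
So a node with three lines, whose assigned line has duration $s$, has norm $T\|D*\tau_s\|_2\le Cs^{-d/4}$.

A node with four lines is multiplication by $TD(y-x)$, with assigned lines of durations $s$ and $s'$ on its two sides. The Schur test with weight $\sqrt D$ gives
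\[
\|\sqrt D\,(\mathrm{Id}\ot\tau_s)\|^2\le\|D*\tau_s*\tau_s\|_\infty\le CT^{-1}s^{-d/4}.
\]
So this node has norm at most $C(ss')^{-d/8}\le C(s^{-d/4}+s'^{-d/4})$.

Following assigned lines from any node leads monotonically to time $0$ or $t$. We can therefore integrate the node times one after another, and each gives at most $Ct^{1-d/4}$. In the second statement, for large $j$ some line of the spine has displacement at least $ct^{1/2-\kappa}$. It is unassigned, and \eqref{b1} makes its norm $\cO(t^\infty)$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:bd}}

\paragraph{Proof of (i).}
The numbers of branching and merging points differ by $n-m$. So Lemma~\ref{l:diag} applies with $v\ge|m-n|$.

\paragraph{Proof of (ii).}
By (i) we may take $m=n$. Let $\mathcal B$ be the event that $(I,J)$ is covered but the connection relation between $I$ and $J$ is not a bijection. Off $\mathcal B$, we have $\chi_t(I,J)=\sum_\pi\one_{E_\pi}$, where $\pi$ runs over permutations and $E_\pi=\{a_i\to b_{\pi(i)}\text{ for all }i\}$. The FKG and BK inequalities give
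\[
0\le\P(E_\pi)-\prod_i\tau_t(b_{\pi(i)}-a_i)\le\P(\mathcal B),
\]
since intersecting paths create extra connections.

On $\mathcal B$ there is a reduced witness with a node. Indeed, a witness without nodes consists of $n$ disjoint paths. An extra connection then provides a stretch joining two of them and otherwise avoiding all of them. Add this stretch, and let the spine run through it. Thus $\P(\mathcal B)$ has norm at most $Ct^\gamma$.

By \eqref{flat} and \eqref{b3}, the restriction of $\tau_t^{\ot n}$ to tuples with repeated entries has norm $o(1)$. Now \eqref{b4} gives (ii).

\paragraph{Proof of (iii).}
Let $(I_1,J_1)$ and $(I_2,J_2)$ be the groups. Let $\mathcal B$ now be the event that $(I,J)$ is covered and a point of one group is connected to a point of the other. Off $\mathcal B$, we have $\chi_t(I,J)=\chi_t(I_1,J_1)\chi_t(I_2,J_2)$.

By M\"obius inversion in the connection relation, $\chi_t(I_i,J_i)$ is a fixed linear combination of indicators of events $E_i$. Each $E_i$ requires a prescribed set of connections that covers $(I_i,J_i)$. As above, $0\le\P(E_1\cap E_2)-\P(E_1)\P(E_2)\le\P(\mathcal B)$. The kernel in (iii) is therefore bounded by $C\P(\mathcal B)$, and the second part of Lemma~\ref{l:diag} applies.

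\paragraph{Proof of (iv).}
By time reversal $M^{2,1}_t=-\frac12(M_t^{1,2})^*$, so it suffices to treat $M_t^{1,2}$. We first show that
\begin{equation}\label{var}
T^{-1}\sum_{b\ne b'}\P(b,b'\in\xi^o_t)\ge2t-Ct^{1+\gamma}-o(1).
\end{equation}
Let $h_u(A)=\E|\xi_u^A|$. The martingale $h_{t-s}(\xi_s^o)$ ends at $|\xi^o_t|$. For every $A$ and $y$,
\[
h_u(A\cup\{y\})-h_u(A)\ge\nu_u-\sum_{a\in A}H_u(a-y).
\]
Apply $x^2\ge2x-1$ to the size of each possible jump in the predictable quadratic variation. With $u=t-s$, this bounds $T^{-1}\operatorname{Var}|\xi_t^o|$ from below by
\[
\int_0^t\Big[(1+\delta)\nu_s(2\nu_u-1)-2\delta\sum_{z\ne o}H_s(z)H_u(z)-2\sum_zH_s(z)(D*H_u)(z)\Big]ds.
\]
Both sums are at most $Ct^\gamma+o(1)$, by \eqref{Dres} and \eqref{b2}. This proves \eqref{var}.

Regard $V_t$ in \eqref{tree} as a step kernel. Its row integrals equal $T^{-1}\sum_{b,b'}V_t(b,b')\le2t+Ct^{1+\gamma}$. By \eqref{var}, those of $V_t-M_t^{1,2}\ge0$ are at most $Ct^{1+\gamma}+o(1)$. By \eqref{b4}, each row of $V_t$ is within $Ct^{1+\gamma/2}+o(1)$ in $L^1$ of the corresponding row of
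\[
2\int_0^t\!\int p_{t-u}(v-a)p_u(b-v)p_u(b'-v)\,dv\,du.
\]
So $|\Delta_t^{1,2}|$ has row integrals at most $Ct^{1+\gamma/2}+o(1)$. It is also bounded by $V_t+V_t'$.

Split the integrals in $V_t$ and $V_t'$ at $u_0=t^{1+\gamma/4}$. The parts with $u\le u_0$ have norm at most $Cu_0^\gamma$, by \eqref{flat}. The other parts have column integrals at most $Ctu_0^{-d/2}$, by \eqref{b3}. The Schur test gives
\[
\limsup_j\|\Delta_t^{1,2}\|\le Cu_0^\gamma+C\big(t^{2+\gamma/2}u_0^{-d/2}\big)^{1/2}\le Ct^{\gamma+\gamma/16}.
\]
This completes the proof of Proposition~\ref{p:bd}. \qed

\section{Inductive argument}

In this section we prove Proposition~\ref{p:ind}. The times $s,u,t$ are powers of $\frac12$. Let
\[
\alpha_*=\sup\{\alpha:\Delta_t^{m,n}=\cO(t^\alpha)\text{ for all }m,n\}.
\]
By Proposition~\ref{p:bd}(ii), $\alpha_*\ge\gamma/2$. There is nothing to prove if $\alpha_*=\infty$. Suppose that it is finite, and put $\beta=\alpha_*+\gamma/2$. Subtract the two versions of \eqref{exp2}, with $s=t$ and $N$ large. Proposition~\ref{p:bd}(i)--(ii) gives
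\begin{equation}\label{rec}
\Delta_{2t}^{m,n}=\Gamma_t\Delta_t^{m,n}+\Delta_t^{m,n}\Gamma_t+\cO(t^\alpha)\qquad\text{for all }\alpha<\beta.
\end{equation}
All kernels here are symmetric within each of their two sets of variables, so $\Gamma_t$ acts as a tensor power of $P_t$.

\subsection{Initialization: the two-point function}

Put $w_t=T^2\tau_t-T'^2\tau_t'$ and $\bar w_t=\int w_t=\nu_t-\nu_t'$.

\begin{lem}\label{l:11}
For all $\alpha<\beta$, we have $\bar w_{2t}=2\bar w_t+\cO(t^\alpha)$ and $\Delta_t^{1,1}=\bar w_tP_t+\cO(t^\alpha)$.
\end{lem}

\begin{proof}
By precompactness in $L^1$, $\Delta_t^{1,1}$ differs by $o(1)$ from convolution with $w_t$. So \eqref{rec} reads $w_{2t}=2p_t*w_t+r_t$, with $\|r_t\|_{L^1}=\cO(t^\alpha)$. Integrating gives the first claim.

Put $w_t^\circ=w_t-\bar w_tp_t$ and $r^\circ_t=r_t-(\int r_t)p_{2t}$. These functions are even, have integral zero and satisfy the same recursion. Hence
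\[
w_t^\circ=\frac ts\,p_{t-s}*w_s^\circ+\sum_{s\le u<t}\frac t{2u}\,p_{t-2u}*r_u^\circ.
\]
By \eqref{b1} and H\"older's inequality, $\int|x|^2|r_u^\circ|=\cO(u^{1+\alpha})$ for all $\alpha<\beta$, and $\int|x|^2|w_s^\circ|=\cO(s^{1+\gamma/4})$. For even $r$ with integral zero, Taylor's formula gives $\|p_v*r\|_{L^1}\le Cv^{-1}\int|x|^2|r|$. So the first term is $\cO(s^{\gamma/4})$ in $L^1$, and the term indexed by $u$ is $\cO(u^\alpha)$. For $u=t/2$ we use the $L^1$ bound directly. Let $j\to\infty$ and then $s\to0$.
\end{proof}

\subsection{Advancement: the higher coefficients}

\begin{lem}\label{l:mn}
Let $0<\beta'\le\beta$. If $\Delta_t^{1,1}=\cO(t^\alpha)$ for all $\alpha<\beta'$, then $\alpha_*\ge\beta'$.
\end{lem}

\begin{proof}
We show by induction on $m+n$ that $\Delta_t^{m,n}=\cO(t^\alpha)$ for all $\alpha<\beta'$. Let $m+n\ge3$, let $\alpha<\beta'$ be close to $\beta'$, and let $\kappa>0$ be small.

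Let $\Lambda_t$ be the restriction of $\Delta_t^{m,n}$ to the set where the $m+n$ points have diameter at most $(m+n)t^{1/2-\kappa}$. Elsewhere the points split into two groups at distance at least $t^{1/2-\kappa}$. Proposition~\ref{p:bd}(iii) and the induction hypothesis therefore give $\Delta^{m,n}_t=\Lambda_t+\cO(t^\alpha)$. By \eqref{rec},
\[
R_t:=\Lambda_{2t}-\Gamma_t\Lambda_t-\Lambda_t\Gamma_t=\cO(t^\alpha).
\]
By its definition and the Gaussian tails, $R_t$ is supported on diameters at most $Ct^{1/2-\kappa}$, up to an error $\cO(t^\infty)$. Iterating,
\begin{equation}\label{iter}
\Lambda_t=\mathcal S_{s,t}\Lambda_s+\sum_{s\le u<t}\mathcal S_{2u,t}R_u,\qquad\text{where }\ \mathcal S_{s,t}K=\sum_{i=0}^{t/s-1}\Gamma_{is}K\,\Gamma_{t-(i+1)s}.
\end{equation}
The errors $\cO(u^\infty)$ are harmless, because $\|\mathcal S_{s,t}K\|\le(t/s)\|K\|$.

Localized kernels obey a better bound. Let $E_r$ be multiplication by the indicator that $m$ points have diameter at most $r$. The row integrals of $E_rP_{2v}^{\ot m}E_r$ are at most $C(r^2/v)^{(m-1)d/2}$. Hence $\|P_v^{\ot m}E_r\|\le C(r^2/v)^{(m-1)d/4}$. If $K$ is supported on diameters at most $Cs^{1/2-\kappa}$, it follows that
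\[
\|\mathcal S_{s,t}K\|\le Cs^{-C_1\kappa}\|K\|\sum_{i=0}^{t/s-1}(1+i)^{-(m-1)d/4}(t/s-i)^{-(n-1)d/4},
\]
where $C_1$ depends only on $m,n$.

If $m+n\ge4$, the sum is at most $C\log(2t/s)$, because $d\ge2$. Since $\Lambda_s=\cO(s^{\gamma/2})$, the first term in \eqref{iter} vanishes as $j\to\infty$ and then $s\to0$. The remaining sum is $\cO(t^{\alpha-C_1\kappa})$.

If $m+n=3$, the sum is at most $C(t/s)^\gamma$. We may assume $\alpha-C_1\kappa>\gamma$, since Proposition~\ref{p:bd}(i) settles the case $\beta'\le\gamma$. The first term in \eqref{iter} now vanishes by Proposition~\ref{p:bd}(iv). The remaining sum is again $\cO(t^{\alpha-C_1\kappa})$. As $\kappa$ is arbitrarily small, this advances the induction.
\end{proof}

\subsection{Proof of Proposition~\ref{p:ind}}

By Lemma~\ref{l:11},
\begin{equation}\label{mass}
\frac{\bar w_{2t}}{2t}-\frac{\bar w_t}t=\cO(t^{\alpha-1})\qquad(\alpha<\beta).
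\end{equation}
For $\alpha<\beta\wedge1$, summing over the scales above $t$ gives $\bar w_t=\cO(t^\alpha)$. Lemmas~\ref{l:11}--\ref{l:mn} then yield $\alpha_*\ge\beta\wedge1$. Since $\beta>\alpha_*$, this means that $\alpha_*\ge1$ and $\beta>1$. So \eqref{mass} is summable over small scales, which proves (i).

If the sequences are matched, summing \eqref{mass} over the scales below $t$ gives $\bar w_t=\cO(t^\alpha)$ for all $\alpha<\beta$. The two lemmas now yield $\alpha_*\ge\beta$, a contradiction. This proves (ii). \qed

\section{Continuum limit}\label{s:cont}

In this section we prove Proposition~\ref{p:cont}.

\subsection{Preliminaries}

A sequence of non-negative random functions $X$ is \emph{regular} if $\E\la X,1\ra^n$ and $\|\E X^{\ot n}\|_{L^2}$ are bounded in $j$, for every $n$. A sequence of random sets is regular if their densities are. If $X$ and $Y$ are independent and regular, then for every kernel $K$ and integer $p\ge1$,
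\begin{equation}\label{pair}
\E|\la X^{\ot m},KY^{\ot n}\ra|^p\le\la\E X^{\ot mp},|K|^{\ot p}\,\E Y^{\ot np}\ra\le C\|K\|^p.
\end{equation}

For a random set $\xi$, let $\rho_n(b)=\P(b_1,\dots,b_n\in\xi)$ on tuples of distinct sites. The $n$th factorial moments of $|\xi|$ and of $|\xi\cap\tilde\xi|$, where $\tilde\xi$ is an independent copy, are $\|\rho_n\|_1$ and $\|\rho_n\|_2^2$. Also $\|\E X^{\ot n}\|_{L^2}^2=\E|\xi\cap\tilde\xi|^n$. So $\xi$ is regular if and only if $T^{-n}\|\rho_n\|_1+\|\rho_n\|_2$ is bounded for every $n$.

Regularity is thus preserved by heat kernel smoothing, by independent unions, and by $\phi\mapsto\Pi(\phi)$ on either lattice. It is also preserved by running the process for a bounded time. Indeed, $\rho_n(t)\le\sum_{m\le n}\rho_m(0)Q_t^{m,n}$ gives the $\ell^2$ bound. For the $\ell^1$ bound, the paths to $b_1,\dots,b_n$ can be chosen to form $m\le n$ disjoint trees rooted in the initial set. Their diagram sums over $b$ to at most $CT^{n-m}$.

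A \emph{test sequence} is a regular sequence $\phi$ such that all moments of $T_*^{-1/2}\|\phi\|_\infty$ tend to zero. If $Y$ is regular, then $P_\vs Y$ is a test sequence. Put $F_h(A,\phi)=\E_Ae^{-\la X_h,\phi\ra}$, and define $F_h'$ likewise. Below, $h=2^{-i}$, and constants depend on the random sets and functions only through their regularity bounds.

\subsection{Comparison over a short time}

\begin{lem}\label{l:step}
Suppose that the two sequences are matched. Let $\phi$ be a test sequence. Let $\xi$ and $\xi'$ be regular sets on the two lattices, with densities $X$ and $X'$, each independent of $\phi$. Assume that $\|P_u(X-X')\|_{L^2}\to0$ in probability for every $u>0$. Then
\[
\limsup_j\E|F_h(\xi,\phi)-F'_h(\xi',\phi)|\le Ch^2.
\]
\end{lem}

\begin{proof}
Run the process from $\xi$. Put $Z=\la X_h,\phi\ra$ and $z_n=\E[Z^n\,|\,\xi,\phi]$. By \eqref{pair}, all moments of $Z$ are bounded.

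\emph{Reduction to moments.} Consider the martingale $\E[Z\,|\,\cF_s,\phi]$, $0\le s\le h$. Changing the state of a site $x$ at time $s=h-u$ changes it by at most $T^{-1}(\tau_u*\bar\phi)(x)$. So its jumps are at most $CT^{-1}\|\phi\|_\infty$, and its predictable quadratic variation is at most
\[
C\int_0^h\big\la X_{h-u},(\tau_u*\bar\phi)^2+D*(\tau_u*\bar\phi)^2\big\ra\,du.
\]
For $u\ge T^{-1/2}$, the integrand is $\la X_{h-u},K\phi^{\ot2}\ra$ with $\|K\|\le Cu^{-d/4}$, by \eqref{flat} and \eqref{b3}. For smaller $u$, we bound one factor $\tau_u*\bar\phi$ by $C\|\phi\|_\infty$, and the contribution vanishes in the limit. By \eqref{pair} and the Burkholder--Rosenthal inequality,
\[
\limsup_j\E|Z-z_1|^{16}\le Ch^{8\gamma}\le Ch^2.
\]
Expand $e^{-Z}$ around $z_1$ to order 15. Since $Z,z_1\ge0$, the remainder is at most $|Z-z_1|^{16}$. Hence
\begin{equation}\label{Psi}
\limsup_j\E|F_h(\xi,\phi)-\Psi(z_1,\dots,z_{15})|\le Ch^2,
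\end{equation}
where $\Psi$ is $e^{-z_1}$ times a universal polynomial. The same holds in the primed model.

\emph{Comparison of moments.} The terms of $Z^n$ with a repeated site contribute at most $n^2T^{-1}\|\phi\|_\infty Z^{n-1}$. By \eqref{exp1} with $N=24$, Proposition~\ref{p:bd}(i) and \eqref{pair}, for $n\le15$,
\[
z_n=\sum_{m<24}\la X^{\ot m},M_h^{m,n}\phi^{\ot n}\ra
\]
up to an error of at most $Ch^2+o(1)$ in $L^2(\P)$. The same formula holds for $z'_n$. In it we may replace $M'$ by $M$, by Proposition~\ref{p:ind}(ii) and \eqref{pair}.

It remains to replace $X'$ by $X$. By \eqref{exp2} and Proposition~\ref{p:bd}, $M_h^{m,n}=\Gamma_uM_{h-2u}^{m,n}\Gamma_u+\cO(u^{\gamma/2})$ for $u<h/2$. For fixed $u$,
\[
\big\la(P_uX)^{\ot m}-(P_uX')^{\ot m},M^{m,n}_{h-2u}(P_u\phi)^{\ot n}\big\ra\to0
\]
in probability, and hence in $L^2(\P)$ by \eqref{pair}. Letting $u\to0$, we obtain $\limsup_j\|z_n-z_n'\|_{L^2(\P)}\le Ch^2$. The gradient of $\Psi$ grows at most polynomially on the positive orthant, so the lemma follows from \eqref{Psi}.
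\end{proof}

\begin{lem}\label{l:swap}
Suppose that the two sequences are matched. Let $\xi$ and $\eta$ be independent regular sets on the two lattices, with densities $X$ and $Y$. Then
\[
\limsup_j\E|F_h(\xi,P_\vs Y)-F_h'(\eta,P_\vs X)|\le Ch^2.
\]
\end{lem}

\begin{proof}
Put $\psi=P_\vs X$ and $\phi=P_\vs Y$, and let $\tilde X$ be the density of $\Pi(\psi)$. Given $\psi$, its mean is $T(1-e^{-\bar\psi/T})$, and the variance of $P_u\tilde X$ in $L^2(\R^d)$ is at most $T^{-1}\|p_u\|_{L^2}^2\la\psi,1\ra$. So $\|P_u(\tilde X-X)\|_{L^2}\to0$ in probability. The same holds for $\Pi(\phi)$ and $\eta$.

Apply Lemma~\ref{l:step} to two copies of the unprimed sequence. It compares $F_h(\xi,\phi)$ with $F_h(\Pi(\psi),\phi)$. Applied to the two given sequences, it compares $F_h(\Pi(\phi),\psi)$ with $F'_h(\eta,\psi)$. By \eqref{dual}, $F_h(\Pi(\psi),\phi)$ and $F_h(\Pi(\phi),\psi)$ have the same conditional expectation given $X$ and $Y$.
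\end{proof}

\subsection{Proof of Proposition~\ref{p:cont}}

\paragraph{Proof of \eqref{hybrid}.}
In the primed model, let $\eta_u$ be the set of sites $x$ such that $(x,u)$ is connected to $\Pi'(g_l)\times\{t_l\}$ for some $t_l>u$. Define $\eta_u^+$ in the same way with $t_l\ge u$. Let $Y_u$ and $Y_u^+$ be the densities. By time reversal, these sets form a contact process run backwards with finitely many independent additions, so they are regular. Put
\[
\Phi_u=\exp\Big(-\sum_{t_l\le u}\la X_{s+t_l},g_l\ra-\la X_{s+u},P_\vs Y_u\ra\Big).
\]
Define $\Phi_u^+$ in the same way, with $t_l<u$ and $Y_u^+$. The two differ only if $u$ is some $t_l$. In that case put $\psi=P_\vs X_{s+u}$. Given $X_{s+u}$ and $\eta_u$, the variable $\la\psi,Y_u^+-Y_u\ra$ has mean $\la\psi,\bar g_l\ra+O(\la\psi,1+Y_u\ra/T')$ and variance at most $C\|\psi\|_\infty\la\psi,1\ra/T'$. Since $P_\vs\bar g_l\to g_l$ uniformly, we obtain $\E|\Phi_u-\Phi_u^+|\to0$.

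Let $h=2^{-i}$ divide every $t_l$, and let $u<t_r$ be a multiple of $h$. Given $\cF_{s+u}$ and $\eta^+_{u+h}$, the conditional expectation of $\Phi^+_{u+h}-\Phi_u$ is a factor in $[0,1]$ times
\[
F_h(\xi_{s+u},P_\vs Y^+_{u+h})-F_h'(\eta^+_{u+h},P_\vs X_{s+u}).
\]
Summing Lemma~\ref{l:swap} over the $t_r/h$ values of $u$ gives
\[
\limsup_j\E\big|\E[\Phi_{t_r}-\Phi_0\,|\,\cF_s]\big|\le Ch.
\]
Letting $h\to0$ proves \eqref{hybrid}.

\paragraph{Proof of \eqref{same}.}
Take $s=0$. The same computation of mean and variance shows that $\la X_0,P_\vs Y_0\ra-\la f,Y_0\ra\to0$ in probability. Also,
\[
\E e^{-\la f,Y_0\ra}=\P(\Pi'(f)\cap\eta_0=\varnothing)=\E e^{-\sum_l\la X'_{t_l},g_l\ra}.
\]
This proves the first statement. As second moments are bounded, the first moments of the two processes also agree asymptotically. By \eqref{exp1} with $n=1$ and $N=2$,
\begin{equation}\label{linear}
\E_{\Pi(sf)}\la X_t,g\ra=s\la f,M_t^{1,1}g\ra+O(s^2)+o(1).
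\end{equation}
Hence $\la f,\Delta_{t_1}^{1,1}g\ra\to0$ for all $f,g\in C_c^+$. Precompactness in $L^1$ gives the second statement.

\paragraph{Tightness.}
Let $g\in C_c^+$ be smooth, let $t$ be bounded, and let $T^{-2}\le h\le1$. Consider the martingale in the proof of Lemma~\ref{l:step}, with $\phi=g$. Its jumps are $O(1/T)$, and its predictable quadratic variation is at most $C\int_0^h\la X_{t+u},1\ra du$. So $\la X_{t+h},g\ra$ is within $C_ph^{1/2}$ of its conditional mean given $\cF_t$, in every $L^p(\P)$.

By \eqref{exp1} and \eqref{pair}, this mean is within $C_ph^\gamma$ of $\la X_t,M_h^{1,1}g\ra$. By \eqref{b1}, the latter is within $Ch^{1/4}\la X_t,1\ra$ of $\la X_t,g\ra$. Therefore
\[
\E|\la X_{t+h}-X_t,g\ra|^p\le C_ph^{p/4}.
\]
The total jump rate is at most $CT|\xi_t|$, so the number of jumps in an interval of length $T^{-2}$ has bounded moments of all orders. The largest oscillation of $\la X,g\ra$ over such intervals thus tends to zero in probability. By Kolmogorov's criterion, $\la X,g\ra$ is tight with continuous limit points. This gives the claim for $X$ in the vague topology. \qed

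\section{The critical value}\label{s:crit}

In this section we prove Theorem~\ref{thm3}. By \eqref{shift}, for small fixed $t$ and $\vth=-1/t$ we have $\nu_t<1$. The process then dies out, by submultiplicativity. It remains to find a fixed $\vth$ at which it survives for all large $L$.

Let $B_i=\sqrt t\,(ie_1+[0,1)^d)$. Choose $A$, independent of $t$, such that $e^A\int_{B_{\pm1}}p_t(y-x)dy\ge5$ for all $x\in B_0$. Put $\vth=A/t$. By \eqref{sandwich}, the upper bounds on $\tau$ and $\bar H$ hold up to time $t$, with constants that depend on $A$ but not on $t$. By \eqref{b4} and \eqref{shift}, for small $t$ and large $L$, each site of $B_0$ has on average at least 4 descendants at time $t$ in each of $B_{\pm1}$.

\paragraph{Confinement.}
Call a path \emph{confined} if it stays within distance $R\sqrt t$ of its starting point. Consider the levels $k$ with $2^{-k}t\ge1/T$. A path that is not confined has an increment larger than $cR2^{-k/8}\sqrt t$ over one of the $2^k$ intervals of some level $k$, or an oscillation of that size within an interval of the last level.

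By the Markov property and \eqref{b1} with $q=4$, the expected number of endpoints of paths with such an increment at level $k$ is at most $CR^{-4}2^{-k/2}$. Such an oscillation requires $cR2^{3k/8}$ arrows within time $2/T$. Since the expected number of paths with $\ell$ arrows in that time is at most $2^\ell/\ell!$, the same bound holds. So we can fix $R$, independent of $t$, such that confined paths give on average at least 3 descendants in each of $B_{\pm1}$.

\paragraph{Block construction.}
Let $N=\lceil KTt\rceil$, where $K\ge1$ is a constant. For a set $S$, put $\mathcal E(S)=\sum_{x\ne y\in S}\bar H_t(x-y)$. Call $S$ \emph{good} if $|S|=N$ and $\mathcal E(S)\le N$. A uniformly chosen $N$-subset of $B_0$ satisfies $\E\mathcal E\le CKt^{2\gamma}N$, because $\|\bar H_t\|_1\le CTt$. So good sets exist for small $t$.

Let $S\subset B_0$ be good, and let $Z_\pm$ count the sites of $B_{\pm1}$ reached from $S$ at time $t$ by confined paths. Inclusion-exclusion gives $\E Z_\pm\ge3N-\frac12\mathcal E(S)\ge2N$. Two such connections either occur disjointly or have endpoints with a common ancestor in $S$. So the BK inequality gives $\operatorname{Var}Z_\pm\le N\,\E|\xi^o_t|^2\le CNTt$, and hence $\P(Z_\pm<N)\le C/K$. In the same way, by \eqref{b2}--\eqref{b3},
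\[
\E\,\mathcal E(\xi_t^S)\le N^2\|\tau_t*\bar H_t*\tau_t\|_\infty+N\|\bar H_t\|_2^2\le CKt^{2\gamma}N.
\]
Thus, with probability at least $1-C/K-CKt^{2\gamma}$, confined paths from $S$ infect a good subset of each of $B_{\pm1}$.

This event depends only on the graphical representation within distance $R\sqrt t$ of $B_0$ during $[0,t]$. Choose $K$ large in terms of $R$, then $t$ small, and then $L$ large. By the comparison theorem \cite[Theorems 4.1 and 4.3]{Du95}, the boxes containing good infected sets dominate a finitely dependent oriented percolation, which survives because its density is close to one. So the contact process survives at $\vth=A/t$ for all large $L$. \qed

\end{document}
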